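\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Ff{\mathbb{F}}
\def\T{{\sf T}}
\def\Ra{{\sf R}}
\def\Yuk{{\sf Y}}
\def\B{{\sf B}}
\def\OO{{\cal O}}
\def\RR{{\cal R}}
\def\cA{{\cal A}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cQ{{\cal Q}}
\def\tr{{\sf tr}}
\def\dR{{\rm dR}}
\def\spec{{\rm Spec}}
\def\diag{{\rm diag}}
\def\ep{\varepsilon}
\def\vt{\vartheta}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Gauss-Manin connection in disguise:\\[4pt] Dwork family over the integers}
\footnote{MSC2020: 14J15, 14J32, 12H25, 33C20.\\
Keywords: Gauss-Manin connection, Dwork family, modular vector field, Frobenius structure, $q$-expansion, instanton numbers.}
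\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Movasati and Nikdelan attached to the Dwork family of Calabi-Yau $n$-folds a complex moduli space $\T$ and a vector field $\Ra$ on it. We show for every $n$ that both are defined over $\Z$, that $\Ra$ exists and is unique over every commutative ring, and that it has a Zariski dense solution whose $q$-expansion has integer coefficients. No prime is inverted. The instanton numbers of all the Yukawa couplings are integers, and modulo each prime the solution is an algebraic curve. The same holds for every hypergeometric Calabi-Yau equation defined over $\Q$, in particular for the fourteen families of threefolds.
\end{abstract}

\section{Introduction}

Ramanujan's relations between the Eisenstein series have two sides. Geometrically they are a vector field on a moduli space of elliptic curves with a basis of de Rham cohomology. Arithmetically they have a solution with integer coefficients, which can be reduced modulo any prime. The project Gauss-Manin connection in disguise carries the first side over to Calabi-Yau varieties, see \cite{Mo}, and Movasati and Nikdelan \cite{MN} did this for the Dwork family in every dimension. This article supplies the second side.

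Fix $n\geq1$ and put $N=n+2$. We write the Dwork family as
\begin{equation}\label{dwork}
bx_0^N+x_1^N+\cdots+x_{n+1}^N-a\,x_0x_1\cdots x_{n+1}=0,\qquad b\Delta\neq0,\quad \Delta=a^N-N^Nb .
\end{equation}
Let $X$ be the mirror variety obtained from \eqref{dwork} by quotient and desingularization. As in \cite{MN}, $H^n_\dR(X)$ stands for the part of its cohomology of rank $n+1$ generated by the holomorphic $n$-form. Let $\Phi$ be the antidiagonal $(-1)^n$-symmetric matrix of size $n+1$ with $\Phi_{i,n+2-i}=1$ for $i\leq\frac{n+2}{2}$. The space $\T$ is the moduli of pairs $(X,[\alpha_1,\ldots,\alpha_{n+1}])$ such that
\[
\alpha_i\in F^{n+1-i}\setminus F^{n+2-i},\qquad [\langle\alpha_i,\alpha_j\rangle]=\Phi ,
\]
where $F^\bullet$ is the Hodge filtration and $\langle\cdot,\cdot\rangle$ the intersection form. The main theorem of \cite{MN} gives coordinates on the complex variety $\T$. It states that there are a unique vector field $\Ra$ and regular functions $\Yuk_1,\ldots,\Yuk_{n-2}$ for which the Gauss-Manin connection satisfies
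\begin{equation}\label{main}
\nabla_\Ra\alpha=\Yuk\alpha,\qquad \Yuk\Phi+\Phi\Yuk^\tr=0 .
\end{equation}
Here $\alpha$ is the column of the $\alpha_i$'s. The matrix $\Yuk$ has superdiagonal $(1,\Yuk_1,\ldots,\Yuk_{n-2},-1)$, or $(1)$ if $n=1$, and zeros elsewhere.

We shall construct a basis of $H^n_\dR(X)$ in which the connection and the intersection matrix $\Omega$ are defined over $\Z$. For a lower triangular matrix of indeterminates $S=(s_{ij})$ with $s_{11}=1$, put
\begin{equation}\label{ring}
\OO=\Z\Big[a,b,\frac1{b\Delta}\Big][s_{ij}]\Big/\big(S\Omega S^\tr-\Phi\big).
\end{equation}
The main result is the following.

\begin{theo}\label{th1}
For every $n\geq1$ we have $\T=\spec(\OO\otimes\C)$. The ring $\OO$ is smooth over $\Z$ if $n$ is odd, and $\OO[\frac12]$ is smooth over $\Z[\frac12]$ if $n$ is even. Moreover:
\begin{description}
\item[(i)] For every commutative ring ${\sf k}$ there are a unique ${\sf k}$-derivation $\Ra$ of $\OO\otimes{\sf k}$ and unique $\Yuk_i\in\OO\otimes{\sf k}$ satisfying \eqref{main}.
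\item[(ii)] There is a ring homomorphism $\OO\to\Z((q))$, $f\mapsto f(q)$, which turns $\Ra$ into $q\frac{d}{dq}$. All the coordinates $a(q)=1+\cdots$, $b(q)=q+\cdots$ and $s_{ij}(q)$ belong to $\Z[[q]]$.
\item[(iii)] For $1\leq i\leq n-2$ let $w_i$ be the number of entries equal to $1$ in the triple $(1,i,n-1-i)$. Then
\[
\pm\Yuk_i(q)=1+\sum_{d\geq1}m_{i,d}\,\frac{d^{w_i}q^d}{1-q^d}\qquad\text{with all } m_{i,d}\in\Z .
\]
\item[(iv)] Every complex solution of $\Ra$ is Zariski dense in $\T$. In particular the $q$-expansion is injective on $\OO\otimes\C$.
\end{description}
\end{theo}

The exponents in (iii) are those predicted by mirror symmetry. There $\Yuk_i$ corresponds to a three-point function with insertions of codimensions $1,i,n-1-i$, see \cite{GMP}, and each divisor contributes a factor $d$.

The proof covers more families. Take $\rho_1,\ldots,\rho_{n+1}\in\Q\cap(0,1)$ with
\begin{equation}\label{rational}
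\prod_{j}(x-e^{2\pi i\rho_j})\in\Z[x].
\end{equation}
With the positive integer $C$ defined in Section \ref{sec2}, let
\begin{equation}\label{pf}
L=\vt^{n+1}-zP(\vt),\qquad P(x)=C\prod_j(x+\rho_j),\qquad \vt=z\frac{d}{dz}.
\end{equation}
The Dwork family has $\rho_j=j/N$, $C=N^N$ and $z=b/a^N$. For $n=3$ there are fourteen choices of parameters. For a general $L$ we replace $H^n_\dR(X)$ by the differential module of $L$. We define $\OO$ and $\T$ by \eqref{ring}, with $\Delta=a^N-Cb$ and with $a$ inverted.

\begin{theo}\label{th2}
Theorem \ref{th1} holds for every operator \eqref{pf} satisfying \eqref{rational}.
\end{theo}

For $n\geq2$ this is the whole possible range of rational parameters in $(0,1)$: Roques \cite{Ro} has shown that without \eqref{rational} no rescaling makes the mirror map $z(q)$ integral.

By (ii) the solution can be reduced modulo a prime $p$, and then (iv) fails. Let $\eta$ be the generator annihilated by $L$, and define the lower triangular matrix $M$ over $\OO[\frac1a]$ by $\alpha=M(\eta,\vt\eta,\ldots,\vt^n\eta)^\tr$. Put
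\begin{equation}\label{defU}
A_d(x)=\prod_{j=0}^{d-1}\frac{P(x+j)}{(x+j+1)^{n+1}},\qquad
\sum_{d=0}^{p-1}(x+d)^iA_d(x)z^d=\sum_{k\geq0}U_{ik}(z)x^k .
\end{equation}
The matrix $U=(U_{ik})_{0\leq i,k\leq n}$ has entries in $\Z_p[z]$.

\begin{theo}\label{th3}
In the situation of Theorem \ref{th1} or \ref{th2}, let $p$ be any prime. Modulo $p$ the matrix $M(q)U(z(q))$ is upper triangular, and its diagonal entries are the $p$-th powers of those of $M(q)$. Consequently the Zariski closure of the solution in $\spec(\OO\otimes\Ff_p)$ is a curve.
\end{theo}

These relations are analogues of $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2$. The top left entry is a Lucas type congruence, which Cao, Elmi and Movasati \cite{CEM} interpret through the Hasse-Witt invariant.

We now compare with earlier work. The results of \cite{MN}, and their continuations \cite{Ni1,Ni2}, are over $\C$. In \cite{MN} solutions are computed for $n=1,2,4$, and for $n=4$ integrality is a numerical observation. Algebraic independence of the $q$-expansions for the mirror quintic is in \cite{Mo}. Part (iv) is a short consequence of the work of Beukers and Heckman \cite{BH}. Integrality of the mirror map is due to Lian and Yau \cite{LY}, Zudilin \cite{Zu}, and Krattenthaler and Rivoal \cite{KR}. Through the identities \eqref{sym} below it gives the integrality needed in (ii) for $n\leq4$, but for $n\geq5$ further series appear.

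The $p$-adic approach to instanton numbers was developed by Kontsevich, Schwarz and Vologodsky \cite{KSV}. The closest result to (iii) is that of Beukers and Vlasenko \cite{BV}. For the Dwork family they prove that $m_{1,d}$ is $p$-integral when $p>n+2$. There is also a symplectic route. When $L$ has a smooth mirror manifold, the mirror theorem \cite{Gi} and the work of Ionel and Parker \cite{IP} give integrality statements for the $m_{i,d}$ multiplied by the degree of that manifold, which is $n+2$ for the Dwork family. That route misses the primes dividing the degree, and the operators without a smooth mirror. Our proof treats all couplings, all operators \eqref{pf} and all primes. Its new point is a conjugation, given in \eqref{twist}, which removes the denominators of the Frobenius operator at small primes.

Section \ref{sec2} collects the properties of $L$. Sections \ref{sec3} and \ref{sec4} construct the moduli spaces and the vector field over $\Z$. Section \ref{sec5} contains the $p$-adic argument. In Section \ref{sec6} we prove the three theorems apart from (iii), which is the subject of Section \ref{sec7}.

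\section{Dwork family and hypergeometric equations}\label{sec2}

Condition \eqref{rational} says that the multiset of the $\rho_j$'s is a union of blocks $\{j/r:\ 0<j<r,\ \gcd(j,r)=1\}$ with $r\geq2$. Let $C$ be the product, over these blocks, of the integers
\[
C_r=\prod_{l\mid r}l^{\,l\mu(r/l)}=r^{\varphi(r)}\prod_{p\mid r}p^{\varphi(r)/(p-1)},
\]
where $\mu$ and $\varphi$ are the functions of M\"obius and Euler. The second expression shows that $P\in\Z[x]$ and that
\begin{equation}\label{content}
p\mid C\ \Rightarrow\ p\mid P,\qquad\qquad n=3\text{ and }2\mid C\ \Rightarrow\ 4\mid P .
\end{equation}
For the last assertion, note that blocks with odd $r$ have even size.

M\"obius inversion of $(ld)!=l^{ld}\prod_{j=1}^l(j/l)_d$ gives
\begin{equation}\label{ratio}
A_d(0)=\prod_{l\geq1}(ld)!^{\,\nu_l},
\end{equation}
where each block contributes $\mu(r/l)$ to $\nu_l$ for $l\mid r$, and in addition $-\varphi(r)$ to $\nu_1$. We put $\gamma_j=\sum_l\nu_ll^j$. Then $\gamma_0=-(n+1)$ and $\gamma_1=0$, so $\gamma_j$ is even for $j\geq1$ and $6\mid\gamma_3$. If $C$ is odd, only odd $l$ occur.

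Let $\delta=1-Cz$, the leading coefficient of $L$. Let $H$ be the differential module over $\Z[z,\frac1\delta]$ generated by $\eta$ with the relation $L\eta=0$. It is free with basis $\eta_j=\vt^j\eta$, $0\leq j\leq n$, and $F^{n-j}$ is the span of $\eta_0,\ldots,\eta_j$. Put $c_n=(-1)^{\lfloor n/2\rfloor}$.

\begin{lemm}\label{pairing}
There is a unique horizontal bilinear form on $H$ with $\langle\eta_0,\eta_j\rangle=0$ for $j<n$ and $\langle\eta_0,\eta_n\rangle=c_n/\delta$. It is $(-1)^n$-symmetric, and
\[
\langle\eta_i,\eta_j\rangle=0\quad(i+j<n),\qquad \langle\eta_i,\eta_{n-i}\rangle=(-1)^ic_n/\delta .
\]
\end{lemm}

\begin{proof}
The rule $\langle\eta_{i+1},\xi\rangle=\vt\langle\eta_i,\xi\rangle-\langle\eta_i,\vt\xi\rangle$ gives uniqueness and the displayed formulas. The parameters are stable under $\rho\mapsto1-\rho$, so the formal adjoint of $L=\sum\ell_k\vt^k$ with respect to $\vt$ is $(-1)^{n+1}L$. Lagrange's identity becomes
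\[
fLg+(-1)^ngLf=\vt\sum_{i+j\leq n}(-1)^i\vt^i(\ell_{i+j+1}f)\,\vt^jg=:\vt\sum_{i+j\leq n}\Gamma_{ij}\,\vt^if\,\vt^jg .
\]
The matrix $\Gamma$ is $(-1)^n$-symmetric and $\Gamma_{i,n-i}=(-1)^i\delta$. The last sum is constant on pairs of solutions, so $\vt\Gamma+{\sf C}^\tr\Gamma+\Gamma{\sf C}=0$, where ${\sf C}$ is the companion matrix of $L$. Hence one of $\pm\Gamma^{-1}$ is the matrix of the required form.
\end{proof}

For the Dwork family $L$ is the Picard-Fuchs operator. By \cite[Proposition 4.1]{MN} and uniqueness, the intersection form is a non-zero constant multiple of this form. We take the constant to be $1$. Over $\C$ this multiplies all the $\alpha_i$'s by one scalar, and changes neither $\T$ nor \eqref{main}.

\section{Moduli space of holomorphic $n$-forms}\label{sec3}

Pull $H$ back by $z=b/a^N$ and put $\omega=\eta/a$, so that $\Delta=a^N\delta$. The vector field $b\partial_b$ acts on the $\eta_j$'s as $\vt$, and $E=a\partial_a+Nb\partial_b$ kills them. Define a ring $R$ and a derivation $D$ by
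\[
\begin{array}{lll}
R=\Z[a,b,\frac1\Delta], & D=\frac1\Delta\big(a^{N-1}b\partial_b+N^{N-1}b\partial_a\big) & \text{for Theorem \ref{th1}},\\[6pt]
R=\Z[a,b,\frac1{a\Delta}], & D=\frac1a\,b\partial_b & \text{for Theorem \ref{th2}}.
\end{array}
\]
In both cases $[E,D]=-D$. The pair $E,D$ has determinant $1$ with respect to $\partial_a,b\partial_b$, so it is a basis of the derivations of $R[\frac1b]$.

For the Dwork family, $\spec(R[\frac1b]\otimes\C)$ is the moduli space of mirror varieties with a holomorphic $n$-form, and $\omega$ is the universal form up to a constant factor. The forms $\partial_a^j\omega$, $0\leq j\leq n$, are a basis compatible with the Hodge filtration, also along $a=0$. This is \cite[Propositions 3.1 and 4.1]{MN}, with $a=Nt_1$ and $b=t_N$. That basis is not suitable at primes dividing $N$, so we use instead
\[
e_i=\nabla_D^{\,i-1}\omega,\qquad e=(e_1,\ldots,e_{n+1})^\tr .
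\]

\begin{prop}\label{lattice}
The $e_i$'s form a basis compatible with the Hodge filtration. Over $R[\frac1a]$ it differs from $\eta_0,\ldots,\eta_n$ by an invertible lower triangular matrix. We have
\[
\nabla_De=\B e,\qquad \nabla_Ee=-\B'e,\qquad \B'=\diag(1,2,\ldots,n+1),
\]
where $\B$ is a companion matrix over $R$. The matrix $\Omega=[\langle e_i,e_j\rangle]$ has entries in $R$, and
\[
\Omega_{ij}=0\quad(i+j\leq n+1),\qquad \Omega_{i,n+2-i}=(-1)^{i-1}c_n/\Delta .
\]
\end{prop}

\begin{proof}
The formula for $\nabla_E$ follows from $\nabla_E\omega=-\omega$ and $[E,D]=-D$. In the Dwork case
\begin{equation}\label{two}
D=\frac1a\,b\partial_b+\frac{N^{N-1}b}{a\Delta}E=-\frac1N\partial_a+\frac{a^{N-1}}{N\Delta}E .
\end{equation}
In both cases, therefore, $e_i$ is $a^{-i}\eta_{i-1}$ plus an $R[\frac1a]$-combination of the preceding $\eta_j$'s. So $\B$ has entries in $R[\frac1a]$.

In the Dwork case $P(x)=N\prod_{k=1}^{N-1}(Nx+k)$, and $N\vt=-a\partial_a$ on sections pulled back from $H$. Thus
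\[
0=(-N)^{N-1}L\eta=(a\partial_a)^{N-1}(a\omega)-N^Nz\prod_{k=1}^{N-1}(a\partial_a-k)(a\omega).
\]
The product applied to $a\omega$ equals $a^N\partial_a^{N-1}\omega$. Cancelling $\partial_a$ on the right in $(a\partial_a)^N=\sum_jS_2(N,j)a^j\partial_a^j$, where $S_2$ denotes Stirling numbers of the second kind, we get
\begin{equation}\label{stirling}
\Delta\,\partial_a^{N-1}\omega=-\sum_{j=1}^{N-1}S_2(N,j)\,a^j\,\partial_a^{j-1}\omega .
\end{equation}
By \eqref{two}, $e_i$ is $(-N)^{1-i}\partial_a^{i-1}\omega$ plus an $R[\frac1N]$-combination of lower derivatives. So the $e_i$'s are a basis along $a=0$ too, and by \eqref{stirling} $\B$ has entries in $R[\frac1N]$. Since $\Delta$ is a unit, $a$ and $N$ generate the unit ideal. Hence $R[\frac1a]\cap R[\frac1N]=R$.

By Lemma \ref{pairing} the first row of $\Omega$ is $(0,\ldots,0,c_n/\Delta)$. The other rows follow from $\Omega_{i+1,j}=D\Omega_{ij}-\langle e_i,\nabla_De_j\rangle$.
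\end{proof}

\begin{rem}\rm
Equation \eqref{stirling} is the formula which \cite[\S4]{MN} verifies for $n\leq4$ and expects for all $n$. Our integral structure is by definition the lattice spanned by the $e_i$'s. We neither use nor assert the existence of a smooth model of $X$ over $\Z$.
\end{rem}

\section{Moduli space of enhanced Calabi-Yau varieties}\label{sec4}

The construction in this section is that of \cite[\S\S5--7]{MN}, carried out in the basis $e$. Put $\alpha=Se$ and
\[
\OO^+=R[s_{ij}]/(S\Omega S^\tr-\Phi),\qquad \OO=\OO^+[\tfrac1b],\qquad m=\lfloor\tfrac{n+1}2\rfloor .
\]
Proposition \ref{lattice} shows that $\spec(\OO\otimes\C)=\T$.

\begin{prop}\label{coord}
All the $s_{ii}$'s are units in $\OO^+$. Let $R'$ be the polynomial ring over $R$ in the $s_{ij}$ with $j\leq i$ and $3\leq i+j\leq2m+1$, with $s_{22},\ldots,s_{mm}$ inverted. If $n$ is odd, then $\OO^+=R'$. If $n$ is even, then $\OO^+[\frac12]=R'[\frac12,\sqrt\Delta]$.
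\end{prop}

\begin{proof}
The antidiagonal equations are $s_{ii}\Omega_{i,n+2-i}s_{n+2-i,n+2-i}=\pm1$, which proves the first claim. By symmetry we need only the entries $(i,j)$ with $i\leq j$ and $i+j\geq n+2$. For odd $n$ those with $i=j$ are trivial, since $\Omega$ is alternating.

Put $l=n+2-i$. For $i<j$ the entry $(i,j)$ of $S\Omega S^\tr$ is $s_{ii}\Omega_{il}s_{jl}$ plus terms involving only row $i$ of $S$ and the $s_{jl'}$ with $l'>l$. For even $n$ and $i=j>m+1$ it is $2s_{jj}\Omega_{jl}s_{jl}$ plus terms involving only the $s_{jl'}$ with $l'>l$. For even $n$ and $i=j=m+1$ the equation is $s_{jj}^2=\Delta$. Going through $S$ from top to bottom, and through each row from right to left, each equation other than this last one eliminates its variable $s_{jl}$.
\end{proof}

This proves the smoothness assertions, and shows that $\T$ is irreducible of dimension $m^2+m+1$. For even $n$ the square root has to be added to the description of $\T$ in \cite[Theorem 1.1]{MN}, as is done there in the examples $n=2,4$.

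A derivation $v$ from $\OO$ to an $\OO$-algebra restricts to $R[\frac1b]$ as $\lambda D-\lambda'E$, for unique $\lambda,\lambda'$ in that algebra. Then
\begin{equation}\label{nabla}
\nabla_v\alpha=\big(v(S)+S(\lambda\B+\lambda'\B')\big)e .
\end{equation}

\begin{prop}\label{field}
Let $\Yuk$ have superdiagonal entries $\Yuk_{i-1}=s_{22}s_{ii}/s_{i+1,i+1}$, $1\leq i\leq n$, and zeros elsewhere. The formulas
\begin{equation}\label{formula}
\Ra|_R=s_{22}D-s_{21}E,\qquad \Ra(S)=\Yuk S-S(s_{22}\B+s_{21}\B')
\end{equation}
define a derivation of $\OO^+$ satisfying \eqref{main}. Conversely, let $v$ be a derivation from $\OO$ to an $\OO$-algebra with $\nabla_v\alpha=\Yuk'\alpha$, where $\Yuk'$ is supported on the superdiagonal and $\Yuk'_{12}=1$. Then $v$ and $\Yuk'$ are the images of $\Ra$ and $\Yuk$.
\end{prop}

\begin{proof}
We begin with the converse. By \eqref{nabla} we have $v(S)+S(\lambda\B+\lambda'\B')=\Yuk'S$. The first row gives $\lambda=s_{22}$ and $\lambda'=s_{21}$. The entries $(i,i+1)$ give $\Yuk'=\Yuk$. This forces \eqref{formula}.

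The right hand side of the second formula in \eqref{formula} is lower triangular with top left entry zero. So \eqref{formula} defines a derivation of the ring $R[s_{ij},s_{ii}^{-1}]$, with no relations imposed. Put $\Psi=S\Omega S^\tr$. Horizontality of the form gives $\Ra(\Psi)=\Yuk\Psi+\Psi\Yuk^\tr$, and so
\[
\Ra(\Psi)\equiv\Yuk\Phi+\Phi\Yuk^\tr\pmod{\Psi-\Phi}.
\]
The right hand side is supported on $i+j=n+1$, where $\Psi$ vanishes identically. Hence both sides are zero modulo $\Psi-\Phi$. Thus $\Ra$ descends to $\OO^+$, and $\Yuk\Phi+\Phi\Yuk^\tr=0$ there. We have $\Yuk_0=1$, and for $n\geq2$ the entry $(1,n)$ of this identity gives $\Yuk_{n-1}=-1$.
\end{proof}

\section{Frobenius structure}\label{sec5}

Fix a prime $p$, with valuation ${\rm v}_p$, and put $\RR=\Z_p[[z]]$. We denote by $\Z_p\langle x\rangle$ the ring of power series whose coefficients tend to $0$. A non-zero such series has finitely many zeros in $\Z_p$, by Strassman's theorem. The next lemma is an analytic form of the congruences of Jacobsthal and Kazandzidis.

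\begin{lemm}\label{gamma}
Put $\kappa=1$ for odd $p$ and $\kappa=(-1)^{\gamma_2/2}$ for $p=2$. There is $g\in1+p^2x^2\Z_p\langle x\rangle$ such that
\[
A_{pd}(0)=\kappa^dg(d)A_d(0)\qquad\text{for all }d\geq0 .
\]
If $p\geq5$, then $g\equiv1\pmod{p^3}$. If $p=3$, then $g\equiv1+\frac32\gamma_3x^3\pmod{27}$. If $p=2$ and $C$ is odd, then $g\equiv1\pmod{16}$.
\end{lemm}

\begin{proof}
Let $Q(x)=\prod_{j=1}^{p-1}(1+px/j)$. Then $(pu)!/u!=p!^u\prod_{i=0}^{u-1}Q(i)$. By \eqref{ratio} and $\gamma_1=0$,
\[
A_{pd}(0)/A_d(0)=\prod_l\prod_{i=0}^{ld-1}Q(i)^{\nu_l}.
\]
We shall find $\Lambda=\sum_{j\geq1}\Lambda_jx^j\in\Z_p\langle x\rangle$ with $\Lambda(x+1)-\Lambda(x)=\log Q(x)$, and put
\[
g(x)=\exp\sum_l\nu_l\Lambda(lx)=\exp\sum_{j\geq2}\gamma_j\Lambda_jx^j .
\]

Let $p$ be odd. Pairing $j$ with $p-j$ gives
\[
\log Q(x)=\sum_{k\geq1}(-1)^{k-1}\frac{p^{2k}}k\,\xi_k\,(x^2+x)^k,\qquad \xi_k=\sum_{j=1}^{(p-1)/2}\frac1{j^k(p-j)^k}.
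\]
Define $\Lambda$ by replacing $(x^2+x)^k$ with the polynomial whose value at a positive integer $u$ is $\sum_{i=0}^{u-1}(i^2+i)^k$. This polynomial is integer-valued of degree $2k+1$. So the $k$-th term of $\Lambda$ has valuation at least $2k-{\rm v}_p(k)-{\rm v}_p((2k+1)!)$. This bound is at least $3$ for $k=2,3$. For $k\geq4$ it is at least $k-{\rm v}_p(k)\geq3$, and it tends to infinity. The first term is $p^2\xi_1(x^3-x)/3$. Since $p\mid\xi_1$ for $p\geq5$ and $\xi_1=\frac12$ for $p=3$, the claims for odd $p$ follow.

Let $p=2$. Take $\Lambda=\sum_{k\geq1}(-1)^{k-1}\frac{2^k}{k}\cdot\frac{B_{k+1}(x)-B_{k+1}(0)}{k+1}$, where the $B_k$ are Bernoulli polynomials. As $2B_{k+1}(x)\in\Z_2[x]$, the $k$-th term has valuation at least $k-1-{\rm v}_2(k(k+1))$. This is positive for $k\geq4$ and tends to infinity. The first three terms add up to $\frac23x^4-2x^3+\frac83x^2-\frac43x$. Thus $\Lambda\in2\Z_2\langle x\rangle$ and $4\mid\gamma_j\Lambda_j$. Since $\exp\log Q(i)=(-1)^iQ(i)$, the formula for $A_{2d}(0)$ holds with the sign $(-1)^{\gamma_2d^2/2}=\kappa^d$.

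Finally, $\log(-u)=\log u$ for odd $u$ shows that $\Lambda(x)+\Lambda(-x)$ vanishes on $\Z$. So $\Lambda_j=0$ for even $j$. If $C$ is odd, then $\gamma_j\equiv\gamma_1=0\pmod8$ for odd $j$, and so $g\equiv1\pmod{16}$.
\end{proof}

Write $z^\ep=\exp(\ep\log z)$ and consider the Frobenius series
\[
y=\sum_{d\geq0}A_d(\ep)z^{d+\ep},\qquad Ly=\ep^{n+1}z^\ep .
\]
For $f\in z^\ep\Q_p[[\ep,z]]$ let $f^\flat$ be the result of $\ep\mapsto p\ep$. Let $f^\sigma$ be the result of $z\mapsto\kappa z^p$ and $\log z\mapsto p\log z$. Then $\vt(f^\flat)=(\vt f)^\flat$ and $\vt(f^\sigma)=p(\vt f)^\sigma$.

Let $\RR[[\vt]]$ be the set of formal sums $\sum_{k\geq0}\lambda_k\vt^k$ with $\lambda_k\in\RR$. Such a sum can be applied to $f^\sigma$, because $\vt$ multiplies the terms of $f^\sigma$ by $p(\ep+d)$. The sums with $\lambda_k\to0$ $p$-adically form a ring $\RR\langle\vt\rangle$, which acts on $f$ and $f^\flat$ as well. All sums converge coefficientwise.

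\begin{prop}
Put $\cA=\sum_{j=0}^{p-1}z^jA_j(\vt)$ and $\tilde y=g(\vt)y$. Then $\cA\in\RR[[\vt]]$ and
\begin{align}
g(\ep)\,y^\flat&=\cA\,\tilde y^\sigma,\label{frob}\\
g(\ep)\,\tilde y^\flat&=\cG\,\tilde y^\sigma,\qquad \cG=\sum_{j=0}^{p-1}z^jg(\vt+j)A_j(\vt)\in\RR[[\vt]].\label{twist}
\end{align}
\end{prop}

\begin{proof}
For $j<p$ the denominator of $A_j(x)$ is a unit in $\Z_p[[x]]$, so $\cA$ and $\cG$ lie in $\RR[[\vt]]$. Note that $A_{d+j}(x)=A_d(x)A_j(x+d)$. By Lemma \ref{gamma} the identity $g(x)A_p(px)=\kappa g(x+1)A_1(x)$ holds at all integers $x\geq0$. After clearing denominators, Strassman's theorem shows that it holds identically. Its product over $x=\ep,\ldots,\ep+d-1$ is $g(\ep)A_{pd}(p\ep)=\kappa^dg(\ep+d)A_d(\ep)$. Hence
\[
g(\ep)A_{pd+j}(p\ep)=A_j(p\ep+pd)\,\kappa^dg(\ep+d)A_d(\ep).
\]
This is the coefficient of $z^{p\ep+pd+j}$ in \eqref{frob}. Applying $g(\vt)$ to \eqref{frob} gives \eqref{twist}.
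\end{proof}

In terms of $y$ alone, the operator in \eqref{frob} is $\cA\,g(\vt/p)$, which has denominators in general. The operator in \eqref{twist} has none, and $\tilde y$ is close enough to $y$ for our purposes.

For $f\in z^\ep\Q_p[[\ep,z]]$ put $I(f)=f|_{\ep=0}$. If $I(f)$ has constant term $1$, define $\tau(f)\in\Q_p[[z]]$ and $f^+$ by
\[
\frac f{I(f)}=1+\ep\big(\log z+\tau(f)\big)+O(\ep^2),\qquad f^+=\frac1\ep\,\vt\Big(\frac f{I(f)}\Big).
\]
Then $I(f^+)=1+\vt\tau(f)$ again has constant term $1$. The map $f\mapsto f^+$ is the operator of Zagier and Zinger \cite{ZZ}. Put
\[
y_0=y,\qquad y_{k+1}=y_k^+,\qquad I_k=I(y_k),\qquad \tau_{k+1}=\tau(y_k).
\]
These series have rational coefficients and do not depend on $p$. By induction $z^{-\ep}y_k$ equals $1$ at $z=0$, so $\tau_k(0)=0$. Define $\tilde y_k$, $\tilde I_k$, $\tilde\tau_k$ in the same way from $\tilde y$.

\begin{prop}\label{integral}
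For all $k\geq0$ we have $I_k,\tilde I_k\in1+z\RR$, $I_k\equiv\tilde I_k\pmod{p^2}$ and $\exp\tau_{k+1}\in1+z\RR$. If $p^2\mid P$, then $I_k\equiv1\pmod{p^2}$.
\end{prop}

\begin{proof}
{\it Step 1: the series $\tilde y$.} This step iterates an argument of \cite[\S2]{BV}. Suppose that $I=I(f)$ has constant term $1$ and that
\begin{equation}\label{hyp}
g(\ep)f^\flat=\sum_k\lambda_k\vt^k(f^\sigma),\qquad\lambda_k\in\RR .
\end{equation}
At $\ep=0$ this reads $I=\sum_k\lambda_kp^k(\vt^kI)^\sigma$. For $d\geq1$ it expresses the $d$-th coefficient of $I$ as a $\Z_p$-combination of those of index at most $d/p$. Hence $I\in1+z\RR$.

Put $v=f/I$. By Leibniz's rule,
\[
g(\ep)v^\flat=\sum_i\Big(\frac1I\sum_{k\geq i}\binom ki\lambda_k\,p^{k-i}(\vt^{k-i}I)^\sigma\Big)\vt^i(v^\sigma).
\]
All the coefficients lie in $\RR$, and the one with $i=0$ equals $1$. Since $\vt(v^\sigma)=p\ep(f^+)^\sigma$, we obtain
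\begin{equation}\label{descent}
g(\ep)v^\flat=v^\sigma+p\ep\,\cH\big((f^+)^\sigma\big),\qquad\cH\in\RR[[\vt]].
\end{equation}
Apply $\vt$ and divide by $p\ep$. The result is $g(\ep)(f^+)^\flat=(1+\vt\cH)(f^+)^\sigma$, which has the form \eqref{hyp} again. In particular $I(f^+)\in\RR$. As $g'(0)=0$, the coefficient of $\ep$ in \eqref{descent} now gives $\tau(f)-\frac1p\tau(f)^\sigma\in\RR$.

Starting from \eqref{twist}, we conclude that $\tilde I_k\in1+z\RR$ and $\tilde\tau_{k+1}-\frac1p\tilde\tau_{k+1}^\sigma\in\RR$ for all $k$.

Suppose that the operator in \eqref{hyp} is $1$ modulo $p^2$. Then $I\equiv I^\sigma$, so $I\equiv1$, and $\cH\equiv0$ modulo $p^2$. If $p^2\mid P$, then $\cG\equiv1\pmod{p^2}$, and so all the $\tilde I_k$'s are $1$ modulo $p^2$.

{\it Step 2: return to $y$.} We claim that $y_k={\cal P}_k\tilde y_k$ with ${\cal P}_k\in1+p^2\RR\langle\vt\rangle$. For $k=0$ take $g(\vt)^{-1}$. Given ${\cal P}_k$, we have $I_k={\cal P}_k(\tilde I_k)\in\tilde I_k+p^2\RR$. The operator $I_k^{-1}\circ{\cal P}_k\circ\tilde I_k$ is $1$ modulo $p^2$ and sends $1$ to $1$. So it equals $1+p^2\cQ\vt$ with $\cQ\in\RR\langle\vt\rangle$, and
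\[
y_k/I_k=\tilde y_k/\tilde I_k+p^2\ep\,\cQ\,\tilde y_{k+1}.
\]
Applying $\vt$ proves the claim with ${\cal P}_{k+1}=1+p^2\vt\cQ$. The coefficient of $\ep$ gives $\tau_{k+1}-\tilde\tau_{k+1}\in p^2\RR$. Therefore $\tau_{k+1}-\frac1p\tau_{k+1}^\sigma\in z\RR$.

{\it Step 3: the Dieudonn\'e-Dwork argument.} Put $h=\exp\tau_{k+1}=\sum h_dz^d$. Then $h^p\in h^\sigma(1+pz\RR)$, also for $p=2$. Suppose that the truncation $\bar h$ of $h$ below degree $d$ is integral. Then $\bar h^p\equiv\bar h^\sigma\pmod p$, and comparing coefficients of $z^d$ gives $ph_d\in p\Z_p$. By induction $h\in1+z\RR$.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

We treat Theorems \ref{th1} and \ref{th2} together. Part (i) is Proposition \ref{field}, applied to the algebra $\OO\otimes{\sf k}$.

\begin{proof}[Proof of {\rm (ii)}]
Proposition \ref{integral} holds for every $p$. Hence
\begin{equation}\label{qk}
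I_k\in1+z\Z[[z]],\qquad q_{k+1}:=z\exp\tau_{k+1}\in z+z^2\Z[[z]]\qquad(k\geq0).
\end{equation}
Put $q=q_1$. Then $\Z[[q]]=\Z[[z]]$ and $q\frac d{dq}=I_1^{-1}\vt$.

The series $v_k=\ep^ky_k/I_k$ satisfy $y=I_0v_0$ and $\vt v_k=I_{k+1}v_{k+1}$. So
\begin{equation}\label{defW}
\vt^iy=\sum_{k\leq i}W_{ik}v_k,\qquad W_{kk}=I_0I_1\cdots I_k ,
\end{equation}
where the $W_{ik}$'s are universal differential polynomials in the $I_j$'s with integer coefficients. The matrix $W=(W_{ik})_{0\leq i,k\leq n}$ is invertible over $\Z[[z]]$. Define a basis $u_0,\ldots,u_n$ of $H\otimes\Z[[z]]$ by $\eta_i=\sum_kW_{ik}u_k$.

The map $\eta_i\mapsto\vt^iy$ from $H\otimes\Q[[z]]$ to $z^\ep\Q[[z]][\ep]/(\ep^{n+1})$ commutes with $\vt$. It is bijective, because $z^{-\ep}\vt^iy$ equals $\ep^i$ at $z=0$. It sends $u_k$ to $v_k$. Thus $\vt u_k=I_{k+1}u_{k+1}$, where $u_{n+1}=0$. The products $G_{ij}=\langle u_i,u_j\rangle$ therefore satisfy
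\[
\vt G_{ij}=I_{i+1}G_{i+1,j}+I_{j+1}G_{i,j+1},\qquad 0\leq i,j\leq n .
\]
At $z=0$ this gives $G_{ij}(0)=0$ for $i+j>n$. Descending induction on $i+j$ then shows that $G_{ij}=0$ for $i+j>n$ and that $G_{i,n-i}$ is constant. By Lemma \ref{pairing}, $G_{ij}=0$ for $i+j<n$, $G_{i,n-i}=(-1)^ic_n$, and
\begin{equation}\label{sym}
\delta\cdot(I_0\cdots I_i)(I_0\cdots I_{n-i})=1,\qquad\text{so that}\quad I_i=I_{n+1-i}\quad(1\leq i\leq n).
\end{equation}

Put $\chi_i=1$ for $i\leq\frac{n+2}2$ and $\chi_{n+2-i}=(-1)^{i-1}c_n$ for $i<\frac{n+2}2$. Note that $\chi_1=\chi_2=1$. The basis $\alpha_i=\chi_iu_{i-1}$ has intersection matrix $\Phi$.

Map $R[\frac1a]$ to $\Z[[z]]$ by $a\mapsto I_0$ and $b\mapsto zI_0^N$. Then $\omega$ becomes $\eta/I_0=\alpha_1$. By Proposition \ref{lattice}, $\alpha=Se$ for a lower triangular $S$ over $\Z[[z]]$ with $s_{11}=1$. This defines homomorphisms $\OO^+\to\Z[[q]]$ and $\OO\to\Z((q))$. The derivation $q\frac d{dq}$ sends $\alpha_i$ to $\chi_i\chi_{i+1}(I_i/I_1)\alpha_{i+1}$ for $i\leq n$, and $\alpha_{n+1}$ to $0$. By the converse in Proposition \ref{field} it is the image of $\Ra$. We also obtain
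\begin{equation}\label{yuk}
\Yuk_i(q)=\pm I_{i+1}/I_1,\qquad M(q)=\diag(\chi_1,\ldots,\chi_{n+1})\,W^{-1}.
\end{equation}
\end{proof}

\begin{proof}[Proof of {\rm (iv)}]
We use \cite[Proposition 3.3 and Theorem 6.5]{BH}. The monodromy group of $L$ is irreducible, since no $\rho_j$ is an integer. If a self-dual hypergeometric group is primitive and infinite modulo scalars, then its Zariski closure is the full symplectic or orthogonal group. Both conditions hold here, because every positive power of the monodromy at $0$ is a single unipotent Jordan block. So the closure has dimension $2m^2+m$. As $L$ is Fuchsian, this is the transcendence degree over $\C(z)$ of the entries of a fundamental matrix ${\sf P}$ of $\vt{\sf P}={\sf C}{\sf P}$, see \cite[Chapters 1 and 5]{PS}.

Take a holomorphic solution of $\Ra$. In the Dwork case $\Ra(a)=s_{22}N^{N-1}b/\Delta\neq0$ along $a=0$, so we may start at a point with $a\neq0$. There $\Ra(z)=s_{22}z/a\neq0$, and $z$ is a local parameter on the solution. Choose ${\sf P}$ so that $V=M{\sf P}$ is the identity at the starting point. By \eqref{main}, $\Ra(V)=\Yuk V$. Hence $V$ stays in the group of upper unitriangular matrices preserving $\Phi$, which has dimension $m^2$.

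From ${\sf P}=M^{-1}V$ we see that $z$ and the entries of $M$ generate a field of transcendence degree at least $1+m^2+m=\dim\T$. Since $\T$ is irreducible, the solution is dense. The series in (ii) are built from the Frobenius solutions of $L$, so they converge and give a solution for small $q\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Define $\tilde v_k$ and $\tilde W_{ik}$ from $\tilde y$ as in \eqref{defW}. By Proposition \ref{integral} the $\tilde W_{ik}$'s lie in $\RR$, and $\tilde W\equiv W\pmod p$. Write $\vt^i\cG=\sum_k\lambda_{ik}\vt^k$, so that $\lambda_{ik}\equiv U_{ik}\pmod p$. Applying $\vt^i$ to \eqref{twist} gives, modulo $\ep^{n+1}$,
\[
\sum_{k=0}^n\tilde W_{ik}\,g(\ep)\tilde v_k^\flat=\sum_{l=0}^nZ_{il}\,p^l\tilde v_l^\sigma,\qquad
Z_{il}=\sum_{k\geq l}\lambda_{ik}p^{k-l}\tilde W_{kl}^\sigma\equiv U_{il}W_{ll}^p\pmod p .
\]
Both $g(\ep)\tilde v_k^\flat$ and $p^k\tilde v_k^\sigma$ have the form $z^{p\ep}(p^k\ep^k+O(\ep^{k+1}))$. So they are two bases over $\Q_p[[z]]$ which differ by an upper unitriangular matrix. That matrix is $\tilde W^{-1}Z$. Reducing modulo $p$ and using \eqref{yuk}, we get the first assertion.

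Since $U(0)$ is the identity, the leading principal minors of $U$ are non-zero modulo $p$. The vanishing of $MU$ below the diagonal then gives $M_{ij}/M_{ii}\in\Ff_p(z)$, and the diagonal gives $M_{ii}^{p-1}\in\Ff_p(z)$. All the coordinates are rational functions of $z$ and $M$, and $z=q+\cdots$ is not constant. So the closure is a curve.
\end{proof}

\section{Enumerative properties of $q$-expansions}\label{sec7}

It remains to prove (iii). Let $n\geq3$, put $t=\log q=\log z+\tau_1$, and denote $q\frac d{dq}$ by a prime. By \eqref{qk} we can write $q_{i+1}=q\prod_d(1-q^d)^{-m_d}$ with $m_d\in\Z$. Then
\[
\frac{I_{i+1}}{I_1}=(\log q_{i+1})'=1+\sum_dm_d\,\frac{d\,q^d}{1-q^d}.
\]
This settles the case $w_i=1$. By \eqref{sym} and \eqref{yuk} the remaining couplings are $\pm K$, where $K=I_2/I_1$. The exponent is $w=2$ for $n\geq4$ and $w=3$ for $n=3$.

Define $f\in q\Q[[q]]$ by $f^{(w)}=K-1$. Then $f=\sum_dm_{1,d}\sum_ll^{-w}q^{dl}$, and
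\[
f(q)-p^{-w}f(q^p)=\sum_dm_{1,d}\sum_{p\nmid l}l^{-w}q^{dl}.
\]
By induction on $d$ it is enough to prove, for every prime $p$, that
\begin{equation}\label{goal}
f(q)-p^{-w}f(q^p)\in\RR .
\end{equation}
This criterion, and the use of the Frobenius lift $q\mapsto q^p$, come from \cite{KSV,BV}. The primes $2$ and $3$ need additional arguments.

We work modulo $\ep^4$, and write $g=1+g_2x^2+g_3x^3+\cdots$ and $U_k=U_{0k}$. Thus $\cA=\sum U_k\vt^k$. By \eqref{defW}, $\tilde y=\sum_{l=0}^3\pi_lv_l$ with $\pi_l\in\RR$. If $g\equiv1\pmod{p^j}$, then $\pi_0\equiv I_0$ and $\pi_1\equiv\pi_2\equiv\pi_3\equiv0$ modulo $p^j$. This always holds with $j=2$.

Put $\beta_k=p^kv_k^\sigma$ and define $\mu_k\in\Q_p[[z]]$ by
\begin{equation}\label{mu}
g(\ep)v_0^\flat=\beta_0+\mu_1\beta_1+\mu_2\beta_2+\mu_3\beta_3
=\frac1{I_0}\,\cA\Big(\sum_{l=0}^3p^{-l}\pi_l^\sigma\beta_l\Big),
\end{equation}
where the second equality is \eqref{frob}. For $\pi\in\RR$ we have $\vt(\pi^\sigma\beta_l)=p(\vt\pi)^\sigma\beta_l+(\pi I_{l+1})^\sigma\beta_{l+1}$. So $\cA(\pi^\sigma\beta_l)$ lies in $\sum_{k\geq l}\RR\beta_k$, and
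\begin{equation}\label{Amod}
\cA(\pi^\sigma\beta_l)\equiv\sum_{k\geq l}U_{k-l}\,(\pi I_{l+1}\cdots I_k)^\sigma\beta_k\pmod p .
\end{equation}
It follows that $\mu_1,\mu_2,p\mu_3\in\RR$, that $\mu_3\in\RR$ for $p\geq5$, and that
\begin{equation}\label{mu1}
I_0\equiv U_0I_0^p,\qquad\mu_1\equiv\frac{U_1}{U_0}\,I_1^p\pmod p .
\end{equation}

For $p=2$ we have $\cA=1+zA_1(\vt)$. By \eqref{content} and the symmetry $\rho\mapsto1-\rho$,
\begin{equation}\label{mod2}
A_1(x)\equiv0\ \ (C\text{ even}),\qquad A_1(x)\equiv\Big(\frac x{1+x}\Big)^{\frac{n+1}2}\ \ (C\text{ odd})\pmod2 .
\end{equation}
In the second case $n$ is odd. Thus $U_1\equiv0$ and $\mu_1\in2\RR$. Hence $\mu_1^k/k!\in\RR$ for all $k$ when $p=2$.

The coefficient of $\ep$ in \eqref{mu} gives $pt=t^\sigma+p\mu_1$. Hence $\mu_1(0)=0$ and $\kappa q^p=q^\sigma\exp(p\mu_1)$. Let $\phi$ be the substitution $q\mapsto\kappa q^p$, $t\mapsto pt$. Taylor's formula gives
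\begin{equation}\label{taylor}
F^\phi=\sum_{k\geq0}\frac{(p\mu_1)^k}{k!}\,(F^{(k)})^\sigma,\qquad F\in\Q_p[[q]][t].
\end{equation}

\subsection{The case $n\geq4$}

Put $F=\frac12t^2+f$, so that $F''=K$. Modulo $\ep^3$ we have $v_0=1+\ep t+\ep^2F$, $v_1=\ep+\ep^2F'$ and $v_2=\ep^2$. The coefficient of $\ep^2$ in \eqref{mu} is
\[
p^2F+g_2=F^\sigma+p\mu_1F'^\sigma+p^2\mu_2 .
\]
Together with \eqref{taylor} it gives
\[
f(q)-\frac{f(\kappa q^p)}{p^2}=-\frac{g_2}{p^2}+\mu_2-\sum_{k\geq2}\frac{p^{k-2}\mu_1^k}{k!}\,(K^{(k-2)})^\sigma .
\]
The right hand side lies in $\RR$. Indeed $p^{k-2}/k!\in\Z_p$ for odd $p$, and $\mu_1^k/k!\in\RR$ for $p=2$.

It remains to remove the sign $\kappa$ when $p=2$. By \eqref{mod2} and $n\geq4$, $x^3$ divides $A_1(x)$ modulo $2$. So the first three columns of $U$ are those of the identity modulo $2$. Theorem \ref{th3} then gives $I_0\equiv I_1\equiv I_2\equiv1$, and so $K\equiv1\pmod2$. The coefficients of $f$ of odd index therefore lie in $2\Z_2$, and $f(-q^2)-f(q^2)\in4\RR$. This proves \eqref{goal}.

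\subsection{The case $n=3$}

Here \eqref{sym} gives $I_3=I_1$ and $I_1I_2I_3=I_1^3K=1/(\delta I_0^2)$. Put $F=\frac16t^3+f$, so that $F'''=K$. We have $v_3=\ep^3$, $v_2'=v_3$, $v_1'=Kv_2$ and $v_0'=v_1$. Integrating, with $z^{-\ep}v_k=\ep^k$ at $z=0$, we find
\begin{align*}
v_2&=\ep^2+\ep^3t,\\
v_1&=\ep+\ep^2F''+\ep^3(tF''-F'),\\
v_0&=1+\ep t+\ep^2F'+\ep^3(tF'-2F).
\end{align*}
The coefficients of $\ep^2$ and $\ep^3$ in \eqref{mu} are
\begin{gather*}
\Xi:=p^2F'+g_2=F'^\sigma+p\mu_1F''^\sigma+p^2\mu_2,\\
pt\,\Xi-2p^3F+g_3=t^\sigma\,\Xi-2F^\sigma-p\mu_1F'^\sigma+p^3\mu_3 .
\end{gather*}
Using $pt-t^\sigma=p\mu_1$ and \eqref{taylor}, we obtain
\begin{equation}\label{cubic}
f(q)-\frac{f(\kappa q^p)}{p^3}=\frac{g_3}{2p^3}+\frac{\mu_1\mu_2-\mu_3}2-\sum_{k\geq3}\frac{p^{k-3}\mu_1^k}{k!}\,(K^{(k-3)})^\sigma .
\end{equation}
The left hand side has no constant term, so constants on the right can be ignored. For $p\geq5$ every term is integral, and \eqref{goal} follows.

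\medskip
{\it The prime $2$.} We must show that $\mu_3$ is constant modulo $2\RR$, and remove $\kappa$.

Let $C$ be odd. Then $\gamma_2\equiv\gamma_0=-4\pmod8$, so $\kappa=1$. Since $g\equiv1\pmod{16}$, only the term $l=0$ of \eqref{mu} survives modulo $2$. By \eqref{mod2}, $A_1(x)\equiv x^2/(1+x^2)$, so $U_3\equiv0$. Now \eqref{Amod} gives $\mu_3\in2\RR$.

Let $C$ be even. By \eqref{content} and Proposition \ref{integral}, $\cA$ and all the $I_k$'s are $1$ modulo $4$. So $W_{ik}$ is $1$ for $i=k$ and $0$ otherwise, modulo $4$. As $4\mid g-1$, this gives $\pi_3\equiv g_3\pmod{16}$. Then \eqref{mu} gives $\mu_3\in g_3/8+2\RR$. Finally, $K\equiv1\pmod4$ implies $f(-q^2)-f(q^2)\in8\RR$.

\medskip
{\it The prime $3$.} We have $3^{k-3}/k!\in\Z_3$ for $k\geq4$. By \eqref{cubic} we must show that $3\mu_3+\mu_1^3K^\sigma$ is constant modulo $3$. Put $c=\gamma_3/6$. Lemma \ref{gamma} and \eqref{defW} give $\pi_3\equiv9c\,I_0I_1I_2I_3\pmod{27}$. From \eqref{mu}, \eqref{Amod} and \eqref{mu1} we get $3\mu_3\equiv c\,(I_1^3K)^3$ and $I_1^3K\equiv U_0/\delta$ modulo $3$. Therefore
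\[
3\mu_3+\mu_1^3K^\sigma\equiv\Big(\Big(c+\frac{U_1}{U_0}\Big)I_1^3K\Big)^3\equiv\Big(\frac{cU_0+U_1}\delta\Big)^3\pmod3 ,
\]
and it suffices to prove
\begin{equation}\label{last}
cU_0+U_1\equiv c\,(1-Cz)\pmod3 .
\end{equation}
If $3\mid C$, then $U_0\equiv1$ and $U_1\equiv0$ by \eqref{content}, and \eqref{last} is clear.

If $3\nmid C$, let $h$ be the number of $\rho_j$'s in $3\Z_3$. By the symmetry $\rho\mapsto1-\rho$,
\[
P(x)\equiv C\,x^h(x+1)^h(x+2)^{4-2h}\pmod3,\qquad h\in\{0,1,2\}.
\]
Hence $x^2$ divides $A_2(x)$ modulo $3$. The value and the derivative of $A_1(x)$ at $0$ are congruent to $(C,C)$, $(0,C)$ and $(0,0)$ for $h=0,1,2$ respectively. In each case \eqref{last} holds if $c\equiv h+1\pmod3$. There are six operators with $3\nmid C$, and the table shows that this is so for each of them.
\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
\text{blocks }r&2,2,2,2&2,2,4&4,4&5&8&10\\ \hline
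c&4&11&18&20&74&144\\ \hline
h&0&1&2&1&1&2\\ \hline
\end{array}
\]
This proves \eqref{goal} and completes the proof of Theorems \ref{th1} and \ref{th2}.\hfill$\square$

\begin{rem}\rm
For the Dwork family with $n=4$, the series computed in \cite[\S8.3]{MN} is $6K^2=6+120960q+4136832000q^2+\cdots$. It gives $m_{1,1}=10080$ and $m_{1,2}=73480680$, in agreement with (iii).
\end{rem}

\end{document}
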